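\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}

\title{Virtual connectedness of the Barbot Anosov locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-Hitchin Anosov representation of a closed surface group into $\SL(3,\R)$ can, after restriction to a subgroup of finite index, be deformed through Anosov representations to a Fuchsian representation with values in the reducible $\SL(2,\R)$. This answers Barbot's connectedness question up to finite covers. It follows that, up to finite index and deformation, there are exactly two kinds of Anosov surface groups in $\SL(3,\R)$.
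\end{abstract}
\maketitle

\tableofcontents

\section{Introduction.}

The fundamental group $\Gamma$ of a closed oriented hyperbolic surface has two classical families of Anosov representations into $\SL(3,\R)$. The first comes from the subgroup $\SO(2,1)$. All deformations of these representations remain Anosov, and they form the Hitchin component \cite{CG93,Lab06}. The second consists of the discrete and faithful representations into a copy of $\SL(2,\R)$ that fixes a vector. We call these \emph{reducible Fuchsian}. They can be deformed to representations with compact image, so only some of their deformations are Anosov.

\medskip

Barbot studied the second family and asked whether it accounts for everything else: \emph{is the space of non-Hitchin Anosov representations connected?} \cite[Question 2]{Bar10}. The different lifts of a hyperbolic holonomy to $\SL(2,\R)$ are distinguished by the signs of their eigenvalues (see also \cite{GW10,KK16}). The question is therefore whether every non-Hitchin Anosov representation is joined, through Anosov representations, to some reducible Fuchsian one.

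\medskip

Barbot treated the reducible representations. Bronstein and Davalo \cite{BD25} used cyclic Higgs bundles to construct unbounded families of Anosov deformations of reducible Fuchsian representations, and this construction was extended in \cite{BDL26}. Lee, Lee and Stecker \cite{LLS21} classified the Anosov representations of triangle reflection groups, whose character varieties have dimension at most one. For an arbitrary non-Hitchin Anosov representation, Faraco and Rungi \cite{FR26} proved that it lies in the same component of the \emph{character variety} as the reducible Fuchsian ones; they report independent proofs by Kassel--Nolte and by Brum--Carvajales--Potrie. That result is a computation of a characteristic class, and does not provide a path of Anosov representations.

\medskip

We show that such a path always exists on a finite cover.

\begin{thm}[{Theorem \ref{thm:mainText}}]\label{thm:main}
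Let $\rho:\Gamma\to\SL(3,\R)$ be Anosov and not Hitchin. There is a subgroup $\Gamma'\subset\Gamma$ of finite index and a continuous path of Anosov representations of $\Gamma'$ from $\rho|_{\Gamma'}$ to a reducible Fuchsian representation.
\end{thm}

\begin{cor}\label{cor:two}
Two Anosov representations $\Gamma\to\SL(3,\R)$ are joined by a path of Anosov representations on some subgroup of finite index if and only if both are Hitchin or neither is.
\end{cor}

An Anosov subgroup of $\SL(3,\R)$ is virtually free or virtually a surface group \cite{CT20}. Hence every Anosov subgroup that is not virtually free is virtually an Anosov deformation of a uniform lattice of $\SO(2,1)$ or of $\SL(2,\R)$. We do not bound the index of $\Gamma'$, and we do not settle Barbot's question in a fixed genus. The theorem shows that a negative answer could only come from an obstruction that disappears in finite covers.

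\medskip

The proof has two stages. We first deform $\rho$, on a finite cover, until one subsurface becomes reducible Fuchsian. We then let this subsurface absorb the rest of the surface.

Both stages use strip deformations of free groups, a version in the flag manifold of the construction of Thurston \cite{Thu86} and Danciger--Gu\'eritaud--Kassel \cite{DGK16}. They open the limit curve at some points and insert round segments. They always preserve transversality, and they allow us to make any proper subsurface with connected boundary Fuchsian. The difficulty is to extend such a deformation to a closed surface group.

\medskip

In the first stage this requires a curve that imitates the inserted segments and still looks like the limit curve of $\rho$ at small scales. In a Heisenberg chart the limit curve resembles the rough vertical curves of \cite{Koz11}, and one of its coordinates has infinite variation. We use this roughness in Lemma \ref{lem:fold}, which is the heart of the paper. An explicit piecewise projective fold near each of many local extrema produces any prescribed vertical displacement, and the folds together preserve transversality. The idea of a motion that improves all constraints at once is borrowed from the expansive motions of \cite{CDR03}. Scott's separability theorem and an iteration along rays then close up the deformation in a finite cover.

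\medskip

In the second stage the deformed curve is imitated by a necklace of many nearly Fuchsian handles. A cyclic cover supplies as many handles as we need, and we move them into position inside a Teichm\"uller space.

\medskip

Section \ref{sec:Anosov} contains criteria for the Anosov property and the properties of limit curves that we use. Strip deformations are treated in Section \ref{sec:strip} and folds in Section \ref{sec:insert}. The two stages are carried out in Sections \ref{sec:seed} and \ref{sec:grow}.

\section{The Anosov property.}\label{sec:Anosov}

Let $G=\SL(3,\R)$, and let $\X=G/\SO(3)$ with base point $o$. Let $H\simeq\SL(2,\R)$ be the subgroup that fixes $e_2$ and preserves $\langle e_1,e_3\rangle$. We identify $\HH$ with $Ho\subset\X$ and its boundary with $\Sc=\R/\pi\Z$. We regard fundamental groups of oriented hyperbolic surfaces as subgroups of $H$, by lifting their holonomy. For $w\in H$ we write $-w$ for $\diag(-1,1,-1)w$. A representation of a subgroup of $H$ is \emph{standard} if it is of the form $w\mapsto\pm w$.

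A \emph{flag} is a pair $\eta=([p],[\ell])$, where $p$ is a vector, $\ell$ is a covector and $\ell p=0$. Two flags are \emph{transverse} if $\ell p'\neq0$ and $\ell'p\neq0$. We write $\F$ for the flag manifold, $N_\eta$ for the unipotent radical of the stabilizer of $\eta$, and $\mathfrak n_\eta$ for its Lie algebra. A sequence $g_no$ \emph{converges to} $\eta$ if all accumulation points of $g_n/\|g_n\|$ have image $\R p$ and all those of $g_n^{-1}/\|g_n^{-1}\|$ have kernel $\ker\ell$.

\subsection{Dominated maps}

The first singular value gap of $g\in G$ is
$$\alpha(g)=2\log\|g\|-\log\|\wedge^2g\|,$$
and we set $\alpha(go,g'o)=\alpha(g^{-1}g')$.

\begin{defn}
A map $f$ from a subset of $\HH$ to $\X$, not necessarily continuous, is \emph{$C$-dominated at scale $R$} if, whenever $d(x,y)\le R$,
$$d(f(x),f(y))\le Cd(x,y)+C,\qquad \alpha(f(x),f(y))\ge d(x,y)/C-C.$$
It is \emph{$C$-dominated} if this holds for $R=\infty$. A family is \emph{uniformly dominated} if one constant $C$ works for all its members.
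\end{defn}

We use the following standard facts \cite{GW12,KLP18,BPS19}. Let $F\subset H$ be convex cocompact, with limit set $\Lambda\subset\Sc$. A representation $\rho:F\to G$ is Anosov if and only if $wo\mapsto\rho(w)o$ is dominated. This condition is open, with locally uniform constants. An Anosov representation has an equivariant limit map $\xi:\Lambda\to\F$, which sends distinct points to transverse flags and depends continuously on $\rho$. If $w_no\to t\in\Lambda$ then $\rho(w_n)o\to\xi(t)$, locally uniformly in $\rho$. In particular the translates of a compact set of flags transverse to $\xi(\Lambda)$ shrink to $\xi(\Lambda)$.

The next statement combines the Morse lemma and the local-to-global principle of Kapovich, Leeb and Porti.

\begin{thm}[{\cite{KLP18,KLP14}}]\label{thm:local}
For every $C$ there are $R$ and $C'$ such that a map from a geodesic segment to $\X$ that is $C$-dominated at scale $R$ is $C'$-dominated.
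\end{thm}

\begin{lem}\label{lem:concat}
Consider a family of maps $\HH\to\X$. Suppose that for each map every geodesic segment is cut into three consecutive pieces, possibly trivial, on which the map is $C$-dominated. Suppose also that the following holds for every sequence of maps and segments.
\begin{itemize}
\item[(T)] Assume that two pieces have lengths tending to infinity, and are adjacent or separated by a piece of bounded length. Then, after extraction and translation by elements of $G$, the images of their inner endpoints are bounded and the images of their outer endpoints converge to transverse flags.
\end{itemize}
Then the family is uniformly dominated.
\end{lem}

\begin{proof}
Let $g_0o,\dots,g_3o$ be the images of the endpoints of the pieces, and let $\Pi_i=g_{i-1}^{-1}g_i$. Since $\|\wedge^2\cdot\|$ is submultiplicative, it suffices to bound $\|\Pi_1\Pi_2\Pi_3\|/\prod\|\Pi_i\|$ from below. Along any sequence we may assume that each $\Pi_i/\|\Pi_i\|$ converges. The limit is invertible for a bounded piece and has rank one for an unbounded piece. By (T), the product of two successive rank one limits, with the possible invertible limit between them, is nonzero. Hence the product of all three limits is nonzero.
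\end{proof}

\begin{lem}\label{lem:funnel}
Let $F\subset H$ be convex cocompact and let $Q$ be the convex hull of its limit set $\Lambda$. Let $(\rho_u)_{u\in[0,1]}$ be a path of Anosov representations of $F$, and let $\xi_u:\Sc\to\F$ extend their limit maps and send distinct points to transverse flags. Let $f_u:\HH\to\X$ be $\rho_u$-equivariant and uniformly bounded on compact sets. Assume that:
\begin{itemize}
\item[(a)] there is $C$ such that, for every $R$, all the $f_u$ are $C$-dominated at scale $R$ outside some bounded neighborhood of $Q$;
\item[(b)] $f_{u_n}(y_n)\to\xi_u(t)$ whenever $u_n\to u$ and $y_n\to t\in\Sc\setminus\Lambda$.
\end{itemize}
Then the $f_u$ are uniformly dominated.
\end{lem}

\begin{proof}
Cut each segment where it enters and leaves the $r$-neighborhood of $Q$, for a large $r$. The outer pieces are uniformly dominated by (a) and Theorem \ref{thm:local}. So is the middle piece, because the $\rho_u$ are Anosov. To check (T), translate a junction into a compact set by $F$. The two outer endpoints then converge to distinct points of $\Sc$, which lie in $\Lambda$ for a middle piece and outside $\Lambda$ for an outer piece. Their images converge to the corresponding values of $\xi_u$.
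\end{proof}

\subsection{Barbot curves}

\begin{defn}
A \emph{Barbot map} on a closed set $P\subset\Sc$ is a map $\xi=([p],[\ell]):P\to\F$ with continuous lifts $p,\ell$ on the preimage of $P$ in $\R$, which change sign under $t\mapsto t+\pi$ and satisfy
$$K(s,t):=\ell(s)p(t)>0\qquad\text{for } s<t<s+\pi.$$
If $P=\Sc$ we call it a \emph{Barbot curve}.
\end{defn}

Barbot proved that an Anosov representation of a closed surface group is Hitchin if and only if its limit curve in $\mathbb{RP}^2$ is null-homotopic \cite{Bar10}. The limit map of a non-Hitchin one is thus a Barbot curve. The basic example is the \emph{round curve} $\xi^\circ$, given by $p(t)=(\cos t,0,\sin t)$ and $\ell(t)=(-\sin t,0,\cos t)$.

For $s<t<s+\pi$, the \emph{round segment} from $\xi(s)$ to $\xi(t)$ consists of the flags whose vector is a nonnegative combination of $p(s),p(t)$ and whose covector is a nonnegative combination of $\ell(s),\ell(t)$. It is a translate of an arc of $\xi^\circ$. By bilinearity, \emph{filling the gaps of a Barbot map with round segments gives a Barbot curve}.

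\medskip

The \emph{chart at} $z$ is defined by a basis in which $p(z+\pi)=e_2$ and $\ell(z)=e_3^*$. The flags transverse to $\xi(z)$ are then $p=(k,y,1)$, $\ell=(-h,1,hk-y)$ with $(k,h,y)\in\R^3$. With these lifts,
\begin{equation}\label{eq:K}
K(s,t)=y(t)-y(s)-h(s)\big(k(t)-k(s)\big).
\end{equation}
An arc in the chart is \emph{ordered} if $K(s,t)$ has the sign of $t-s$. This holds for $\xi$ on $(z,z+\pi)$. The coordinate $k$ is determined by $z$ up to affine changes. The element
$$U_z^T=1-T\,p(z)\otimes\ell(z)\in N_{\xi(z)}$$
acts as the vertical translation $y\mapsto y+T$.

\medskip

For $I=(0,\pi/2)$ let
$$\D(I)=\{p_2^2<p_1p_3,\ \ell_2^2<-\ell_1\ell_3\}\subset\F.$$
This is an open neighborhood of $\xi^\circ(I)$, invariant under the stabilizer of $I$ in $H$. We set $\D(wI)=w\D(I)$ for $w\in H$.

\begin{lem}\label{lem:D}
If $I,I'$ are disjoint open intervals, every flag of $\D(I)$ is transverse to $\D(I')$ and to $\xi^\circ(\Sc\setminus I)$.
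\end{lem}

\begin{proof}
A matrix of $\SL(2,\R)$ with nonnegative entries does not decrease the product of two positive coordinates. Hence $\D$ is monotone, and we may take $I=(0,\pi/2)$ and $I'=(\pi/2,\pi)$. If $p_2^2<p_1p_3$ and $\ell_2^2<\ell_1\ell_3$, then $|\ell_1p_1+\ell_3p_3|>|\ell_2p_2|$. The same holds if $\ell_2=0$ and $\ell_1\ell_3\geq0$. The other pairing is symmetric.
\end{proof}

\begin{lem}\label{lem:limit}
Let $\xi$ be the limit map of an irreducible non-Hitchin Anosov representation of a closed surface group $\Gamma\subset H$.
\begin{enumerate}
\item Every interval contains points $t_1,\dots,t_4$ such that the $[p(t_i)]$ form a projective frame. For such points $\sum\mathfrak n_{\xi(t_i)}=\mathfrak{sl}(3,\R)$.
\item There is $C$ such that $|K(s,r)|+|K(r,t)|\le C|K(s,t)|$ whenever $r$ is between $s$ and $t$ and $|s-t|\le1$.
\item In every chart, $k$ has infinite variation on every interval.
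\end{enumerate}
\end{lem}

\begin{proof}
(1) Translates of an interval exhaust the complement of a point. By irreducibility no arc of $[p]$ lies in a line, so every arc contains a frame. The Killing orthogonal of $\sum\mathfrak n_{\xi(t_i)}$ is the common stabilizer of the $\xi(t_i)$, which is zero.

(2) Computed in the chart at $z$, the ratios $K(s,r)/K(s,t)$ and $K(r,t)/K(s,t)$ are continuous $\Gamma$-invariant functions of a distinct triple $(z,s,t)$ and of $r\in[s,t]$. They are bounded, since $\Gamma$ is cocompact on distinct triples. Take $z$ far from $[s,t]$.

(3) Write $k_z$ for the coordinate in the chart at $z$. Suppose that it has finite variation on an interval. Fine partitions then give subintervals $[s_n,t_n]$ on which the ratio of $|k_z(t_n)-k_z(s_n)|$ to the variation tends to $1$. By cocompactness on the triples $(z,s_n,t_n)$, some $k_{z'}$ is monotone on an interval. Expanding this interval by the powers of an element of $\Gamma$, we find $z''$ such that $k_{z''}$ is monotone on its whole domain. The set of such points is closed and invariant, so it is all of $\Sc$.

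Thus $\R$ is the union of the two closed sets
$$\{z\mid \pm\det(p(z),p(s),p(t))\ge0\text{ for all }z<s<t<z+\pi\}.$$
They are exchanged by $z\mapsto z+\pi$, so both are nonempty and they intersect. Then $[p]$ lies in a line, a contradiction.
\end{proof}

\section{Strip deformations.}\label{sec:strip}

Let $F\subset H$ uniformize a compact hyperbolic surface with one geodesic boundary component. Let $\Lambda$ be its limit set and $\Omega=\Sc\setminus\Lambda$. Cutting $\HH/F$ into a disk along complete geodesics gives a symmetric free generating set $\mathcal A$ and disjoint closed intervals $(I_a)_{a\in\mathcal A}$, such that $a$ maps the complement of the interior of $I_{a^{-1}}$ onto $I_a$. Let $J_1,\dots,J_m$ be the closures of the complementary intervals. Their translates tile $\Omega$, and we call the endpoints of the tiles \emph{joints}. The joints can be chosen in any dense $F$-invariant subset of $\Omega$. We call one generator of each pair $\{a,a^{-1}\}$ \emph{positive}.

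Let $\rho:F\to G$ be Anosov, and let $\xi$ be an equivariant Barbot curve extending its limit map. A \emph{configuration} consists of an Anosov representation $\rho'$ of $F$ and elements $g_1,\dots,g_m\in G$ with the following property: the arcs $\rho'(w)g_i\xi(J_i)$ and the limit map of $\rho'$, in their original cyclic order, form a Barbot map with one gap at each joint.

\begin{prop}\label{prop:strip}
Choose points $x_i\in J_i$. There is a path $(\rho_u,g_{1,u},\dots,g_{m,u})_{u\in[0,1]}$ that starts at $(\rho,1,\dots,1)$, consists of configurations for $u>0$, and has the following properties.
\begin{enumerate}
\item For small $u$ we have $g_{i,u}=1$, and $\rho_u(a)=U_z^{-u}U_{z'}^{u}\rho(a)$ for each positive generator $a$, where $I_a=[z,z']$.
\item The representation $\rho_1$ is standard and $g_{i,1}\xi(x_i)=\xi^\circ(x_i)$. The arcs $g_{i,1}\xi(J_i)$ can be made as small as we wish.
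\end{enumerate}
\end{prop}

\begin{proof}
\emph{Opening the strips.} For a positive generator $a$, normalize the lifts so that $K(z,z')=1=-K(z',z)$. The groups $U_z,U_{z'}$ generate a copy of $\SL(2,\R)$, which we write in the basis $(p(z),p(z'))$. Set $\rho^T(a)=M_T\rho(a)$, where
$$M_T=U_z^{-T}U_{z'}^T=\begin{pmatrix}1&T\\0&1\end{pmatrix}\begin{pmatrix}1&0\\T&1\end{pmatrix}\quad(T\le1),\qquad M_T=M_1\exp\begin{pmatrix}0&T-1\\T-1&0\end{pmatrix}\quad(T\ge1).$$
The matrix $M_T-1$ has nonnegative entries, and $M_T$ has positive entries for $T>0$. The element $\rho^T(a^{-1})\rho(a)$ has the same two properties with respect to $I_{a^{-1}}$.

Let $P_a$ and $L_a$ be the convex hulls of $[p](I_a)$ and $[\ell](I_a)$, formed with continuous lifts. To a vector $v$ with $\ell(z)v\ge0\ge\ell(z')v$, the map $M_T$ adds a nonnegative combination of $p(z)$ and $p(z')$. So $M_TP_a\subset P_a$, and dually $M_TL_a\subset L_a$. Hence, for $b\ne a^{-1}$,
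\begin{equation}\label{eq:nest}
\rho^T(a)P_b\subset P_a,\qquad\rho^T(a)L_b\subset L_a.
\end{equation}

To make the nesting strict, let $(\delta_n)$ increase strictly to a small limit. Let $\widehat P_a$ be the closed convex hull of the sets $\rho(w)B$, where $wb$ ranges over the reduced words beginning with $a$, with $b\in\mathcal A$, and $B$ is the $\delta_{|w|}$-neighborhood of $P_b$. Since $\rho$ is Anosov, these sets shrink uniformly as $|w|\to\infty$. Therefore $\widehat P_a$ is close to $P_a$, and for $b\neq a^{-1}$ the set $\rho(a)\widehat P_b$ lies in the interior of $\widehat P_a$ and in the region $\ell(z)>0>\ell(z')$. It follows that $\rho^T(a)\widehat P_b$ lies in the interior of $\widehat P_a$. By the multicone criterion \cite{BG09,BPS19}, $\rho^T$ is Anosov for all $T\geq0$.

By \eqref{eq:nest} and the dual argument, the limit flags and the arcs indexed by $I_a$ lie in $M_TP_a\times M_TL_a$. For $T>0$ such flags are transverse, with the required signs, to all of $\xi(J_i)$, endpoints included. By equivariance, $(\rho^T,1,\dots,1)$ is a configuration.

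\emph{Straightening.} For $T\ge1$ we can write $\rho^T(a)=X_a\diag(e^T,1,e^{-T})Y_a$ with $X_a,Y_a$ independent of $T$. The flags $\eta_a=X_a\xi^\circ(0)$ and $\eta_{a^{-1}}=Y_a^{-1}\xi^\circ(\pi/2)$ are interior to the round segments across $I_a$ and $I_{a^{-1}}$. So the $m$ flags $\eta_a$ and the $m$ arcs $\xi(J_i)$ are disjoint subsets of one Barbot curve. Take a chart at another point of this curve, and number these $2m$ objects in order. As $\lambda$ decreases from $1$ to $0$, move the $j$-th object by
$$(k,h,y)\mapsto(\lambda k,\ \lambda h,\ \lambda^2y+(1-\lambda)j).$$
This map is projective for $\lambda>0$. Between objects $j$ and $j'$ the pairing \eqref{eq:K} becomes $\lambda^2K+(1-\lambda)(j'-j)$, so it keeps its sign. At $\lambda=0$ the objects are points of a vertical line, which we move into $\xi^\circ$ by a path in $G$.

Move $X_a,Y_a$ continuously so that they follow the flags $\eta_a,\eta_{a^{-1}}$. Using the identity components of the stabilizers of $\xi^\circ(0)$ and $\xi^\circ(\pi/2)$, we can make them end in $H\cup H\diag(1,-1,-1)$. This whole family is compact. If $T$ was chosen large enough, ping-pong shows that all the representations are Anosov and that the arcs, collapsed or not, remain transverse to each other and to the limit set. The signs persist by continuity.

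At the end each generator preserves the cyclic order of an infinite subset of $\xi^\circ$, so it lies in $H$. We have reached a Schottky subgroup of $H$ with marked points, with the same pattern of intervals as $F$ and the $x_i$. Moving the intervals, the side pairings and the points, we reach a standard representation with marked points $\xi^\circ(x_i)$.

Finally, transversality is open along this compact path. So we may stop contracting each arc around the image of $\xi(x_i)$ once it is small enough, and carry it along by a path in $G$. This gives a path of configurations satisfying (1) and (2).
\end{proof}

\section{Inserting segments in a limit curve.}\label{sec:insert}

In this section and the next, $\Gamma\subset H$ is a closed surface group and $\rho:\Gamma\to G$ is irreducible, Anosov and not Hitchin, with limit map $\xi$. A continuous family of maps $\xi_u$, defined on an open subset of $\Sc$, is \emph{asymptotic to $\xi$} if it has continuous lifts such that
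$$K_u(s,t)/K(s,t)\to1\qquad\text{as } |s-t|\to0,$$
locally uniformly in $(u,s)$. We will imitate the path of Proposition \ref{prop:strip} by such a family.

\subsection{Hinges}

To \emph{hinge} a curve at $x$ by $n\in N_{\xi(x)}$ is to apply $n$ to the part of the curve on the right of $x$.

\begin{lem}\label{lem:hinge}
A bounded number of hinges, by elements of a bounded set, multiplies $K(s,t)$ by a factor that tends to $1$ as $|s-t|\to0$. The convergence is uniform in the positions of the hinges.
\end{lem}

\begin{proof}
Write $n-1=p(x)\otimes\phi+v\otimes\ell(x)$ with $\phi p(x)=0=\ell(x)v$. For $s\le x\le t$, the pairing changes by
$$K(s,x)\cdot\phi p(t)+\ell(s)v\cdot K(x,t).$$
This is $o(K(s,t))$ by Lemma \ref{lem:limit}(2). The case $t\le x\le s$ is the same, with $n^{-1}$. The inequality of Lemma \ref{lem:limit}(2) survives at small scales, so we can iterate.
\end{proof}

\begin{lem}\label{lem:twist}
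Let $x$ be the attracting fixed point of $\gamma\in\Gamma$, and let $A$ be the identity component of the centralizer of $\rho(\gamma)$. Let $J$ be a closed interval with right endpoint $x$, and let $d$ range over a compact subset of $A$. There is a continuous family of Barbot maps $\xi^d$ on $J$, obtained from $\xi$ by hinges at finitely many fixed interior points, such that $\xi^d=d\xi$ near $x$ and $\xi^1=\xi$. It can be chosen arbitrarily uniformly close to $\xi$.
\end{lem}

\begin{proof}
Enlarge $J$ so that $\gamma^{-1}J\subset J$. Choose $x_0$ just to the left of $x$ and put $x_i=\gamma^ix_0$. By Lemma \ref{lem:limit}(1) and the implicit function theorem, every $d$ near $1$ is a product of four hinges at fixed points of $(x_0,x_1)$, which depend smoothly on $d$ and are trivial for $d=1$. Conjugating by $\rho(\gamma)^i$ realizes the same $d$ in $(x_i,x_{i+1})$. Perform these hinges for $N\le i<N+n$. The resulting arc equals $d^n\xi$ near $x$.

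For $d$ near $1$, the elements $d^j\rho(\gamma)^i$ with $0\le j\le i$ contract a neighborhood of $\xi([x_0,x_1])$ to $\xi(x)$ uniformly as $i\to\infty$. So the arc converges to $\xi$ as $d\to1$, and also as $N\to\infty$, uniformly in $n$.

We claim that it is a Barbot map for $d$ in a neighborhood of $1$ that is independent of $N$ and $n$. Consider $s<t$ separated by some hinge. Translating by an element $d^{-j}\rho(\gamma)^{-i}$ reduces to the case $N=0$, $s\le x_1$. Close pairs are then separated by boundedly many hinges, and Lemma \ref{lem:hinge} applies. The other pairs are handled by uniform convergence. This proves the claim. Apply it to $d^{1/n}$, with $n$ and then $N$ large.
\end{proof}

\subsection{Folds}

\begin{lem}\label{lem:fold}
Fix the chart at $z$, a closed interval $V\subset(z,z+\pi)$, and $T_0,\epsilon>0$. Let $\zeta$ range over a compact family of ordered arcs, defined on a compact interval containing $V$ and equal to $\xi$ on $V$. There are ordered arcs $\zeta^T$, continuous in $\zeta$ and $T\in[0,T_0]$, with $\zeta^0=\zeta$, such that:
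\begin{enumerate}
\item $\zeta^T=\zeta$ on the left, and $\zeta^T=U_z^T\zeta$ on the right, of a compact interval interior to $V$;
\item $\zeta^T$ is asymptotic to $\xi$ in the interior of $V$;
\item on $V$, the coordinate $k$ of $\zeta^T$ takes values in $k(V)$, and $h$ changes by at most $\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{One fold.} Let $I\subset V$ be a compact interval such that $k=0$ at its endpoints and $k>0$ somewhere on it. Put $Z=I\cap\{k=0\}$ and $m=y-hk$. For $r\in Z$ we have $K(s,r)=m(r)-m(s)$. As $\zeta$ is ordered, $m$ maps the components of the complement of $Z$ to disjoint intervals, in the same order.

Call a component \emph{positive} if it lies in $I$ and $k>0$ on it. Let $E\subset\R$ be the union of the images of the positive components. Using Lebesgue measure, put
$$\mu(s)=|E\cap(-\infty,m(s)]|,\qquad \nu=m-\mu.$$
Both are nondecreasing $1$-Lipschitz functions of $m$. The function $\nu$ is constant on each positive component, and $\mu$ is constant on each other component. Let $k_+$ be $\max(k,0)$ on $I$ and $0$ elsewhere. The \emph{fold of size} $\omega\ge0$ is the arc
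$$\ell'=(-h+\lambda\mu,\ 1,\ -m),\qquad p'=(k,\ y-\lambda\mu k+\lambda mk_+,\ 1+\lambda k_+),\qquad\lambda=\omega/|E|.$$
Multiplying out gives
\begin{equation}\label{eq:fold}
\ell'(s)p'(t)-K(s,t)=
\begin{cases}
\lambda k(t)\big(\nu(t)-\nu(s)\big)&\text{if }k_+(t)>0,\\
-\lambda k(t)\big(\mu(t)-\mu(s)\big)&\text{otherwise.}
\end{cases}
\end{equation}
This vanishes unless $Z$ meets $[s,t]$, and it vanishes for $s=t$, so we have an arc of flags. \emph{For $t\in I$ and any $s$, it is zero or has the sign of $t-s$.} Its absolute value is at most $\lambda|k(t)K(s,r)|$, where $r$ is the point of $Z\cap[s,t]$ closest to $t$. By Lemma \ref{lem:limit}(2), the fold is asymptotic to $\xi$.

The fold is trivial on the left of $I$. On the right it is the shear $(k,h,y)\mapsto(k,h-\omega,y-\omega k)$. The new coordinate $k$ is $k/(1+\lambda k_+)$. The construction commutes with all shears $(k,h,y)\mapsto(k,h+\beta,y+\beta k+\beta')$.

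\emph{Where to fold.} By Lemma \ref{lem:limit}(3), $k$ is nowhere monotone. After shrinking $V=[v,v']$, there are therefore $v<a<a'<v'$ with $k>k(a)$ on $[v,a)$ and $k<k(a')$ on $(a',v']$. For small $\delta>0$, choose an even $n$ and $a\le r_1\le\dots\le r_n\le a'$ that maximize the truncated variation
$$\sum_j(-1)^jk(r_j)-n\delta/2,$$
with $n$ minimal. The maximum exists by uniform continuity. Put $r_0=v$ and $r_{n+1}=v'$. Moving one point, deleting two points and inserting two points give, respectively:
\begin{itemize}
\item on $[r_{j-1},r_{j+1}]$, the function $(-1)^jk$ is maximal at $r_j$;
\item $|k(r_{j+1})-k(r_j)|>\delta$ for $1\le j<n$;
\item on $[r_j,r_{j+1}]\cap[a,a']$, the function $(-1)^jk$ never increases by more than $\delta$.
\end{itemize}
Take $\delta'>0$ very small and put $c_j=k(r_j)-(-1)^j\delta'$. Let $I_j$ be the convex hull of the set of points of $[r_{j-1},r_{j+1}]$ where $(-1)^j(k-c_j)\ge0$. On $I_j$ we have $|k-k(r_j)|\le\delta+o(1)$ as $\delta'\to0$. Hence $I_1<\dots<I_n$ are disjoint, $k=c_j$ at the endpoints of $I_j$, and
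\begin{equation}\label{eq:side}
(-1)^j(c_j-k)\ge0
\end{equation}
on $I_{j\pm1}$ and on the two components of $V\setminus\bigcup I_i$ adjacent to $I_j$. The $I_j$ lie in a compact interval interior to $V$ that does not depend on $\delta$. By Lemma \ref{lem:limit}(3), the sum $\Xi=\sum(-1)^jc_j$ tends to infinity as $\delta\to0$.

\emph{All folds together.} On each $I_j$ perform the fold of size $\omega=T/\Xi$, in the coordinates $((-1)^j(k-c_j),(-1)^jh,y)$. The order is irrelevant, since folds commute with shears. Since $n$ is even, the shears add up to $U_z^T$, and $h$ changes by at most $\omega$. This gives (1), (2) and (3) for small $\delta$.

It remains to see that the arc is ordered. Let $s<t$; the other case is symmetric. If $t\in I_i$, perform the $i$-th fold first, which leaves $K(s,t)$ positive. Let $\kappa$ be the new value of $k(t)$. It equals $k(t)$, or lies between $k(t)$ and $c_i$. By \eqref{eq:fold}, the other folds add
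\begin{equation}\label{eq:sum}
\sum_j\theta_j(-1)^j(c_j-\kappa)
\end{equation}
to $K(s,t)$. Here $\theta_j=\omega$ if $I_j$ lies between $s$ and $t$, $\theta_j\in[0,\omega]$ if $s\in I_j$, and $\theta_j=0$ otherwise. By convexity we may assume that $\theta_j=\omega$ on a range of consecutive indices and $\theta_j=0$ elsewhere.

Group the terms in pairs, starting from the side of $s$. Each pair contributes $\omega|c_j-c_{j+1}|\geq0$. At most one term remains, the one closest to $t$. If $t\in V$, it is nonnegative by \eqref{eq:side}. If $t\notin V$, a term can remain only when $s$ lies in the convex hull of the $I_j$. In that case $K(s,t)$ is bounded below independently of $\delta$, while the remaining term is $O(\omega)$. So the new pairing is positive for small $\delta$.
\end{proof}

\subsection{Imitating a strip deformation}

\begin{prop}\label{prop:imitate}
Let $F\subset\Gamma$ be a subgroup as in Section \ref{sec:strip}. There is a path of Anosov representations $(\rho_u)_{u\in[0,1]}$ of $F$, and a continuous family of equivariant Barbot curves $\xi_u$ extending their limit maps, such that:
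\begin{enumerate}
\item $(\rho_0,\xi_0)=(\rho|_F,\xi)$, and $\xi_u$ is asymptotic to $\xi$ on $\Omega$;
\item $\rho_1$ is standard, and $\xi_1(I)\subset\D(I)$ for every component $I$ of $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the joints among the attracting fixed points of elements of $\Gamma$. Apply Proposition \ref{prop:strip} and fill the gaps with round segments. If the final arcs are small enough, the filled curve at $u=1$ is close to $\xi^\circ(I)$ over a fundamental domain of $I$. It then satisfies (2), and so does any good enough equivariant approximation. We construct such an approximation at one joint $x$ of each orbit.

Let $J,J'$ be the tiles on the left and on the right of $x$. Let $z$ be the other endpoint of the cutting geodesic that ends at $x$. After translating by an element of $G$, the two arcs are $\xi(J)$ and $g_u\xi(J')$. For $u$ at most some $u_0>0$, we have $g_u=U_x^{-u}U_z^u$. For $u\ge u_0$, both $g_u\xi(x)$ and $U_z^{u_0}\xi(x)$ are transverse to $\xi(x)$.

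Let $x'>x$ be close to $x$, let $T_u=\min(u,u_0)$, and let $A$ be as in Lemma \ref{lem:twist}. The Gauss decomposition gives a continuous factorization
$$g_u=d_un_uU_z^{T_u}n'_u,\qquad d_u\in A,\quad n_u\in N_{\xi(x)},\quad n_u'\in N_{\xi(x')},$$
with $d_u=n_u'=1$ for $u\le u_0$. The factors converge uniformly as $x'\to x$.

First replace $\xi$ on $J$ by $\xi^{d_u}$, using a family from Lemma \ref{lem:twist} that does not depend on $x'$. This changes nothing for $u\le u_0$. For $u\ge u_0$ the arcs and the limit map still form a Barbot map, provided that the family is close enough to $\xi$.

Next let $\zeta_u$ be equal to $n_u^{-1}\xi$ on the left of $x$, to $\xi$ on $V=[x,x']$, and to $n'_u\xi$ on the right of $x'$. By Lemma \ref{lem:hinge}, it is an ordered arc of the chart at $z$ on a closed neighborhood $O$ of $x$ that is independent of $u$ and $x'$. We take $O$ so small that $\xi^{d_u}=d_u\xi$ on $O\cap J$. On $O$ we define $\xi_u=d_un_u\zeta_u^{T_u}$, using Lemma \ref{lem:fold}. This agrees with $\xi^{d_u}$ on the left of $V$ and with $g_u\xi$ on the right. Extending equivariantly, and by the limit maps on $\Lambda$, we get a continuous family satisfying (1).

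Now let $x'\to x$, and let $\epsilon\to0$ in Lemma \ref{lem:fold}. On $V$ the coordinates $k,h$ of $\zeta_u^{T_u}$ become constant. By \eqref{eq:K}, $y$ stays between its end values up to a vanishing error. So $\xi_u(V)$ converges to the round segment across the joint, uniformly in $u$, and the rest of the curve converges uniformly.

Two points of $O$ are transverse by Lemma \ref{lem:fold}. Two points of one tile that lie outside the translates of the intervals $V$ are transverse by Lemma \ref{lem:twist}. Modulo $F$, the remaining pairs involving a point of $\Omega$ converge to a compact set of transverse pairs. Hence $\xi_u$ is a Barbot curve for all $u$ once the approximation is good enough.
\end{proof}

\section{Construction of a Fuchsian subsurface.}\label{sec:seed}

Let $\Sigma$ be a compact hyperbolic surface with one geodesic boundary component, uniformized by $\Delta\subset H$. Let $c\in\Delta$ be a boundary element, and let $\sigma:\Delta\to G$ be a representation with $\sigma(c)=c$.

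\begin{defn}
A \emph{$\sigma$-surface} is a closed hyperbolic surface $M$ with a decomposition and a representation $\pi_1M\to G$ of the following kind. The surface is the union of a connected subsurface $M_0$ with geodesic boundary, the \emph{Fuchsian part}, and of finitely many disjoint copies of $\Sigma$, the \emph{islands}. The representation is standard on $\pi_1M_0$. The universal cover of each island adjacent to $\widetilde M_0$ is $w\widetilde\Sigma$ for some $w\in H$, and on its stabilizer the representation is $\sigma$ transported by conjugation by $w$.
\end{defn}

A $\sigma$-surface without islands is reducible Fuchsian. Varying the metric on $M_0$, with fixed boundary lengths, and varying the twists along $\partial M_0$ gives a continuous family of $\sigma$-surfaces.

\begin{thm}\label{thm:seed}
There are $(\Sigma,\sigma)$ and a finite cover $S'$ of $S=\HH/\Gamma$ such that:
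\begin{enumerate}
\item $\rho|_{\pi_1S'}$ is joined through Anosov representations to a $\sigma$-surface with one island, whose Fuchsian part has genus $2$;
\item all $\sigma$-surfaces are Anosov, and have uniformly dominated equivariant maps $\HH\to\X$ that restrict to the inclusion on $\widetilde M_0$.
\end{enumerate}
\end{thm}

Choose $F\subset\Gamma$ uniformizing a surface $\Sigma_0=Q/F$ of genus $2$ with one boundary component, for instance a subsurface of a double cover of $S$. We may assume $o\in Q$. Let $(\rho_u,\xi_u)$ be given by Proposition \ref{prop:imitate}.

\subsection{Frames}

\begin{lem}\label{lem:frames}
There are $\rho_u$-equivariant maps $g_u:\Gamma\to G$, continuous in $u$, with $g_0=\rho$ and the following properties.
\begin{enumerate}
\item For each $\gamma'\in\Gamma$, we have $g_u(\gamma)^{-1}g_u(\gamma\gamma')\to\rho(\gamma')$ as $d(\gamma o,Q)\to\infty$, uniformly in $u$.
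\item Let $f_u(y)=g_u(\gamma)o$, where $\gamma o$ is an equivariantly chosen nearest orbit point to $y$. The maps $f_u$ are uniformly dominated.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $u_n\to u$ and $d(\gamma_no,Q)\to\infty$. After translation by $F$ and extraction, $\gamma_no\to x\in\Omega$ and $\gamma_n^{-1}o\to b\in\Sc$. We claim that there are $h_n\in G$ such that $h_n^{-1}\xi_{u_n}\circ\gamma_n\to\xi$ uniformly.

The function $\Theta_u=K_u/K$, extended by $1$ on the diagonal of $\Omega$, is positive and continuous in $(u,s,t)$ off the diagonal of $\Lambda$. Since $\xi$ is equivariant, $\xi_{u_n}\circ\gamma_n$ has lifts $p_n,\ell_n$ such that
$$\ell_n(s)p_n(t)=K(s,t)\,\frac{\Theta_{u_n}(\gamma_ns,\gamma_nt)}{\Theta_{u_n}(\gamma_ns,x)\,\Theta_{u_n}(x,\gamma_nt)}.$$
If one of $s,t$ is fixed and different from $b$, the fraction tends to $1$ uniformly in the other. Choose $s_1,s_2,s_3\ne b$ such that the $\ell(s_i)$ form a basis, and define a linear map $\Pi_n$ by $\ell(s_i)\Pi_n=\ell_n(s_i)$. Then $\Pi_np_n\to p$ uniformly, so $\Pi_n$ is eventually invertible. Pairing with three fixed values of $p_n$ gives $\ell_n\Pi_n^{-1}\to\ell$ uniformly. Rescaling $\Pi_n^{-1}$ into $G$ proves the claim.

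Fix $t_1,\dots,t_4$ as in Lemma \ref{lem:limit}(1). By the claim, outside finitely many cosets $F\gamma$ we can define $g_u(\gamma)$ as the element that sends each $[p(t_i)]$ to $[p_u(\gamma t_i)]$. In each remaining coset choose a representative $\gamma$ and put $g_u(w\gamma)=\rho_u(w)\rho(\gamma)$. The claim then holds with $h_n=g_{u_n}(\gamma_n)$, and (1) follows.

For $t\ne b$ we have $\gamma_nt\to x$. So any limit of $h_n/\|h_n\|$ maps $p(t)$ into $\R p_u(x)$, and these vectors $p(t)$ span $\R^3$. Together with the dual statement, this gives $h_no\to\xi_u(x)$. This is hypothesis (b) of Lemma \ref{lem:funnel}, and hypothesis (a) follows from (1).
\end{proof}

Let $P$ be a complementary half-plane of $Q$. Let $M_0$ be any compact hyperbolic surface whose boundary components are geodesics of the same length as $\partial\Sigma_0$. A \emph{model map} is a map $\HH\to\X$ that is the inclusion on $\widetilde M_0$ and equals $wf_1w^{-1}$ on each complementary half-plane $wP$, for some choice of elements $w\in H$.

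\begin{lem}\label{lem:model}
The model maps, for all $M_0$, are uniformly dominated.
\end{lem}

\begin{proof}
Cut segments at the $1$-neighborhood of $\widetilde M_0$. On this neighborhood the map is at uniformly bounded distance from the inclusion, because $\rho_1$ is standard. We check (T) at a junction. Up to translation by $H$, it lies in a compact subset of $P$, and the map is $f_1$ on $P$. Let $I$ be the interval at infinity of $P$. The image of the outer piece converges to some $\xi_1(t)\in\D(I)$, with $t\in I$. The image of the other long piece converges to one of the following: a flag of $\xi^\circ(\Sc\setminus I)$, a flag of $\D(I')$ with $I'$ disjoint from $I$, or a flag $\xi_1(t')$ with $t'\in I\setminus\{t\}$. Transversality follows from Lemma \ref{lem:D} in the first two cases, and holds in the third because $\xi_1$ is a Barbot curve.
\end{proof}

\subsection{Closing up}

\begin{proof}[Proof of Theorem \ref{thm:seed}]
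Choose $C$ such that every map within distance $1$ of some $f_u$, or of a model map, is $C$-dominated. Let $R$ be given by Theorem \ref{thm:local}.

Take a geodesic triangulation of $S$ whose only vertex is the image of $o$. The frames define flat $G$-valued cocycles on $\HH/F$, by
$$\mathbf a_u(\gamma o,\gamma'o)=g_u(\gamma)^{-1}g_u(\gamma').$$
The cocycle $\mathbf a_0$ is lifted from $S$. By Scott's theorem \cite{Sco78}, every compact subset of $\HH/F$ embeds in a finite intermediate cover of $S$. For large $r$, choose such a cover $S'$ in which the $3r$-neighborhood of $\Sigma_0$ embeds. Consider the cochain on $S'$ that equals $\mathbf a_u$ on the edges within distance $r$ of $\Sigma_0$, and $\mathbf a_0$ on the others.

Mark an interior point in each triangle of $S$. Call a triangle of $S'$ \emph{remote} if its marked point is at distance at least $r/2$ from $\Sigma_0$. The \emph{curvature} of a triangle is the product of the cochain along its boundary. It is trivial except on remote triangles. By Lemma \ref{lem:frames}(1), its largest distance $\eta$ to the identity tends to $0$ as $r\to\infty$, and on edges at distance at least $r/3$ the cochain becomes uniformly close to $\mathbf a_0$. We remove the curvature by changing such edges by $O(\eta)$, with a constant independent of $S'$.

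\medskip

From each marked point of $S$ choose finitely many rays that avoid the vertex, in such a way that every sector of angle $\pi/2$ contains four rays whose endpoints are as in Lemma \ref{lem:limit}(1). Let $m$ be the total number of rays. Since $\rho$ is Anosov, parallel transport for $\mathbf a_0$ along a ray with endpoint $t$ contracts $\mathfrak n_{\xi(t)}$ exponentially. Given $\kappa>0$, truncate the rays at a large length $L$ at which the contraction factor is less than $\kappa$. In any cover, each triangle contains the ends of at most $m$ lifts of these segments. Each edge is crossed a number of times that is bounded in terms of $L$.

To each remote triangle assign four segments in one sector. If the triangle is within distance $2r$ of $\Sigma_0$, take the sector pointing away from $\Sigma_0$. For $r\gg L$, all these segments end in remote triangles and cross only edges at distance at least $r/3$ from $\Sigma_0$.

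Changing the value on an edge moves any chosen factor of the curvature of one adjacent triangle to the other, up to conjugation. Doing this successively on the edges crossed by a segment, we move a factor $\exp X$ from its first triangle to its last, and restore the curvature of the intermediate triangles. The edges change by $O_L(|X|)$. The factor arrives conjugated by a transport close to that of $\mathbf a_0$. If $X\in\mathfrak n_{\xi(t)}$, it therefore arrives with size at most $2\kappa|X|$, as long as the cochain stays close enough to $\mathbf a_0$.

By Lemma \ref{lem:limit}(1), the curvature of each remote triangle is a product $\exp X_1\cdots\exp X_4$ of such factors. They depend smoothly on the curvature and satisfy $|X_i|\le C_1\eta$, with $C_1$ independent of $L$. Move all these factors, in a fixed order. Afterwards the curvature is again carried by remote triangles, and its size is at most $C_2m\kappa\eta$ with $C_2$ independent of $L$. We choose $\kappa$ so that this is at most $\eta/2$, and then we take $r$ large. The iteration converges to flat cocycles $\mathbf a'_u$ on $S'$, with total change $O_L(\eta)$. They are continuous in $u$, and $\mathbf a'_0=\mathbf a_0$.

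\medskip

Integrating $\mathbf a'_u$ from the frame $g_u(1)$ gives representations $\rho'_u$ of $\pi_1S'$ and equivariant maps $f'_u$. These maps coincide with $f_u$ on the $r/4$-neighborhood of $Q$, and $\rho'_u|_F=\rho_u$. If $r$ is large, then on each ball of radius $R$ the map $f'_u$ is within distance $1$ of a translate of a piece of $f_u$ or of $f_0$. By Theorem \ref{thm:local}, all the $\rho'_u$ are Anosov. This proves (1), with $\Sigma=\overline{S'\setminus\Sigma_0}$ and $\sigma=\rho'_1|_{\pi_1\Sigma}$.

For any $\sigma$-surface, consider the equivariant map that is the inclusion on $\widetilde M_0$ and $wf_1'w^{-1}$ on each adjacent $w\widetilde\Sigma$. On a ball of radius $R$ that meets a lift of $M_0$, it is a translate of a model map. On any other such ball it is a translate of $f_1'$. Theorem \ref{thm:local} gives (2).
\end{proof}

\section{Absorbing the islands.}\label{sec:grow}

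We fix $(\Sigma,\sigma)$ as in Theorem \ref{thm:seed}. Let $\varepsilon$ be the central element of $H$ for which $\varepsilon c$ has positive eigenvalues.

\subsection{Deforming one island}

Let $I$ be the gap of the limit set of $\Delta$ that is preserved by $c$. Replacing $c$ by its inverse if necessary, we assume that it moves $I$ in the positive direction. The limit map of $\rho'_1$ is a $\sigma$-equivariant Barbot curve. It agrees with $\xi^\circ$ at a limit point $x_0\in I$ of $F$.

Apply Proposition \ref{prop:strip} to $\sigma$ and this curve, and keep only the orbit of $x_0$ and the limit set. Filling the gaps with round segments gives Anosov representations $\sigma_u$ of $\Delta$ with equivariant Barbot curves. Here $\sigma_0=\sigma$ and $\sigma_1$ is standard, so that $\sigma_1(c)=c$, as $c$ is a product of commutators. The part of the curve over $I$ is piecewise round, and it equals $\xi^\circ(I)$ for $u=0$ and $u=1$.

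Put $b(t)=(\varepsilon c)^tb(0)$, where $b(0)\in H$ is chosen so that $b(0)\xi^\circ(0)=\xi^\circ(x_0)$ and the matrix entry $(b^{-1}\dot b)_{31}$ is $1$. We can write the part of the curve over $I$ as $t\mapsto b_u(t)\xi^\circ(0)$, for a continuous family of piecewise smooth paths $b_u:\R\to G$ with $b_u^{-1}\dot b_u$ uniformly bounded and
\begin{equation}\label{eq:lift}
b_u(t+1)=\sigma_u(c)b_u(t)\varepsilon,\qquad (b_u^{-1}\dot b_u)_{31}=1,\qquad b_0=b,\quad b_1=\pm b.
\end{equation}
Indeed, lift the homotopy of arcs equivariantly to $G$, starting from $b$. The entry $(b_u^{-1}\dot b_u)_{31}$ does not vanish on a round segment, so it stays positive. The stabilizer of $\xi^\circ(0)$ has contractible components, so we can arrange that $b^{-1}b_1$ is a constant diagonal matrix with entries $\pm1$. Positivity then forces $b_1=\pm b$. Finally we normalize the entry to $1$ by a reparametrization and a constant diagonal factor on the right.

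Let $a_s=\diag(s^{1/2},1,s^{-1/2})$, and let $E_{31}$ be the elementary matrix. For $|t'-t|\le L/s$, \eqref{eq:lift} gives
\begin{equation}\label{eq:zoom}
a_s^{-1}b_u(t)^{-1}b_u(t')a_s=\exp\big(s(t'-t)E_{31}\big)+O_L(s^{-1/2}).
\end{equation}
For $s$ larger than some $s_0$, the points $y(t,s)=b(t)a_so$ parametrize the half-plane bounded by $I$, minus a neighborhood of its boundary geodesic. Define
$$\phi_u(y(t,s))=b_u(t)a_so,$$
and extend $\phi_u$ to a $\sigma_u$-equivariant map $\HH\to\X$ that is bounded on compact sets. By \eqref{eq:zoom}, on a ball of given radius far inside the half-plane, $\phi_u$ is close to a translate of the inclusion. Lemma \ref{lem:funnel} shows that the $\phi_u$ are uniformly dominated.

\subsection{A necklace of handles}

\begin{prop}\label{prop:absorb}
There is an integer $n$ with the following property. Consider a $\sigma$-surface whose Fuchsian part has genus at least $n+2$, and one of its islands. The representation is joined through Anosov representations to that of a $\sigma$-surface in which this island has become part of the Fuchsian part.
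\end{prop}

\begin{proof}
\emph{The necklace.} Let $U=\exp E_{31}\in H$. Choose $X,Y,Z\in H$ with $[X,Y]Z=U$ that uniformize a torus with one cusp $U$ and one geodesic boundary $Z$. By \eqref{eq:zoom}, the hyperbolic elements
$$U_n=a_n^{-1}b(0)^{-1}b(1/n)a_n$$
converge to $U$. Choose $X_n\to X$ and $Y_n\to Y$ in $H$ with $[X_n,Y_n]Z=U_n$. For large $n$ they uniformize, together with $Z$, a torus with two geodesic boundary components, obtained by opening the cusp. Let $W$ be its cyclic cover of degree $n$ defined by $X_n,Y_n\mapsto0$ and $Z\mapsto1$. It has genus $n$, an outer boundary $Z^n$, and an inner boundary
\begin{equation}\label{eq:relation}
U_n^n=\Big(\prod_{i=0}^{n-1}Z^i[X_n,Y_n]Z^{-i}\Big)Z^n.
\end{equation}
The element $U_n^n$ is $\varepsilon c$ written in the frame $b(0)a_n$. So $W$ can be glued to $\Sigma$.

By Theorem \ref{thm:seed}(2), we can deform the Fuchsian part and the twists freely without losing the Anosov property. We arrange that the chosen island is surrounded by $W$, glued as above. The two remaining handles provide a further simple closed curve that separates $W$ from the other islands. Shortening it puts these islands as far from $W$ as we wish. In the frame $b(0)a_n$, the representation on the $i$-th handle of $W$ is $Z^i(\pm X_n,\pm Y_n)Z^{-i}$, and on the outer boundary it is $Z^n\varepsilon$.

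\medskip

\emph{The deformation.} Fix a choice of signs. The first cohomology of the free group $\langle\pm X,\pm Y\rangle$ with coefficients in $\R^2$ has dimension $2$. Since $1$ is not an eigenvalue of $[X,Y]$ on $\R^2$, a nonzero class is represented by a cocycle that vanishes on $[X,Y]$. Multiply it by a small $\tau>0$ and use it as a translation part, that is, as the entries $(1,2)$ and $(3,2)$. We obtain a pair $(X',Y')\in G^2$ with $[X',Y']=[X,Y]$.

This pair acts on $\R^3$ as a non-split extension of two non-isomorphic absolutely irreducible modules. Its centralizer in $\mathfrak{sl}(3,\R)$ is thus zero. The image of the differential of the commutator map is the orthogonal of that centralizer \cite{Gol84}. So the commutator map is a submersion at $(X',Y')$, and it has a local section $\mathbf s$ through this point.

By \eqref{eq:zoom}, the elements
$$U_{i,u}=a_n^{-1}b_u(\tfrac in)^{-1}b_u(\tfrac{i+1}n)a_n$$
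tend to $U$ as $n\to\infty$, uniformly in $i$ and $u$. For large $n$ we can put $(X_{i,u},Y_{i,u})=\mathbf s(U_{i,u}Z^{-1})$, using the section for the signs of the $i$-th handle. By \eqref{eq:lift},
$$(b_u(0)a_n)^{-1}\sigma_u(c)\,b_u(0)a_n=U_{0,u}\cdots U_{n-1,u}\,\varepsilon=\Big(\prod_{i=0}^{n-1}Z^i[X_{i,u},Y_{i,u}]Z^{-i}\Big)Z^n\varepsilon .$$
Comparing with \eqref{eq:relation}, we obtain a path of representations of the closed surface group. It is $\sigma_u$, written in the frame $b_u(0)a_n$, on the island. It is $Z^i(X_{i,u},Y_{i,u})Z^{-i}$ on the $i$-th handle, and it is constant beyond $W$.

For $u=0$ and $u=1$ the pairs $(X_{i,u},Y_{i,u})$ equal $\mathbf s([X_n,Y_n])$. This pair is joined to $(\pm X_n,\pm Y_n)$ by a path of size $O(\tau)$ with constant commutator: first scale up a translation part close to the one chosen above, then move in a fiber of the submersion. We add these paths at both ends. The resulting path starts at the given $\sigma$-surface. It ends at a $\sigma$-surface whose Fuchsian part contains the chosen island, because $\sigma_1$ is standard and $b_1=\pm b$.

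\medskip

\emph{The Anosov property.} Let $W^*$ be $W$ minus the collar of its inner boundary that is bounded by the curve $s=n$. In the quotient of $W$ by $\Z/n$, this curve converges to the embedded horocycle of length $1$. Hence $W^*/(\Z/n)$ converges to a compact surface. Mark the images $m_i$ of the points $y(i/n,n)$.

The fundamental groupoid of $W^*$ at the marked points is freely generated by the boundary arcs from $m_i$ to $m_{i+1}$ and by two loops at each $m_i$, all of bounded length. The representations above assign $U_{i,u}$ to the arcs, with an extra factor $\varepsilon$ on the last one, and the current pairs to the loops. This defines a frame at every lift of a marked point. Along the collar these frames are the $b_u(i/n)a_n$. Along the outer boundary the transition from one frame to the next is exactly $Z$, up to the factor $\varepsilon$, as it was before the deformation.

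Define an equivariant map $\HH\to\X$ as follows. Over the island and the collar, use $\phi_u$. Over $W^*$, apply the frame of a nearest marked point to $o$. Beyond $W$, use the map of Theorem \ref{thm:seed}(2). On a ball that avoids the lifts of $W^*$, this map is uniformly dominated.

Now consider a ball of radius $R$ that meets a lift of $W^*$. We may assume that it avoids all islands, and that $s\geq ne^{-3R}$ on its part in the collars. If all transitions are given their values in $H$, the map on this ball is at distance at most $C_0$ from a translate of the inclusion, with $C_0$ independent of $R$, $\tau$ and $n$. The actual map differs from this one through a number of transitions that is bounded in terms of $R$. By \eqref{eq:zoom} and the choice of the pairs, each of them is perturbed by $O(\tau)+o(1)$ as $n\to\infty$. So the actual map is within $C_0+1$ of a translate of the inclusion, if $\tau$ is small and $n$ is large in terms of $R$ and $\tau$.

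There is thus a constant $C$, independent of $R$, such that the maps are $C$-dominated at scale $R$ for suitable $\tau$ and $n$. Choose $R$ by Theorem \ref{thm:local}, then $\tau$, then $n$. These choices depend only on $(\Sigma,\sigma)$, and the whole path is Anosov.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:mainText}
Every non-Hitchin Anosov representation $\rho$ of a closed oriented surface group into $\SL(3,\R)$ is joined, on a subgroup of finite index and through Anosov representations, to a reducible Fuchsian representation.
\end{thm}

\begin{proof}
Suppose first that $\rho$ is irreducible. Theorem \ref{thm:seed} deforms it, on a finite cover, to a $\sigma$-surface with one island and a Fuchsian part of genus $2$. Let $n$ be given by Proposition \ref{prop:absorb}. Pass to the cyclic cover of degree $n+1$ dual to a nonseparating simple closed curve of the Fuchsian part. It is a $\sigma$-surface, for the same $\sigma$, with $n+1$ islands and a connected Fuchsian part of genus $n+2$. Apply Proposition \ref{prop:absorb} to the islands one after another. The genus of the Fuchsian part only increases, and at the end there is no island left.

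The reducible case goes back to Barbot \cite{Bar10}, and we recall the argument. A representation is Anosov if and only if the logarithmic gap between the first two eigenvalue moduli grows linearly in the translation length \cite{KP22}. So the path of conjugates from $\rho$ to its semisimplification is Anosov, endpoint included. The invariant line of the semisimplification is one of the three lines of the Anosov splitting over the unit tangent bundle. By connectedness it is the same one everywhere, so reversing the geodesics shows that it is the middle one. The complementary factor is then Anosov. Hence the representation is $\chi j\oplus\chi^{-2}$, with $j$ Fuchsian and $\chi$ a positive character. Replace $\chi$ by $\chi^t$ for $t\in[0,1]$. The gap is affine in $t$, so this path is Anosov.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
The homotopy class of the limit curve in $\mathbb{RP}^2$ is unchanged by deformations and by restriction to subgroups of finite index, and it detects Hitchin representations. The Hitchin representations form a path-connected set of Anosov representations. Two non-Hitchin representations can be deformed, on a common subgroup of finite index, to reducible Fuchsian ones. Conjugation by $\diag(1,-1,-1)$ in the connected group $G$ reverses the orientation of $\HH$, and Teichm\"uller space is connected. So we may assume that they are two lifts of one hyperbolic holonomy. These agree on a subgroup of index at most $2$.
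\end{proof}

\end{document}
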